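# The random coding exponent is exact below the critical rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a discrete memoryless channel of positive capacity that has an output letter reachable from every input. We prove that its reliability function equals the random coding exponent on an interval of rates strictly below the critical rate. We also prove that the sphere-packing bound is never tight where it exceeds the random coding bound. Such an interval was previously known for the binary symmetric and Gaussian channels. A main step is that the union bound is tight, up to a constant factor, for every sufficiently reliable code. The same methods give exact exponents below the critical density for stationary point processes under additive noise. For Gaussian noise, the exponent at every subcritical density equals the ground-state energy exponent of the Gaussian core model, and Poltyrev's bound is exact for $\alpha\le\sqrt{2\pi/e}$.

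## 1. Results

### 1.1 Discrete memoryless channels

Logarithms are natural. Let $W:\mathcal X\to\mathcal Y$ be a discrete memoryless channel (DMC). Its reliability function $E(R)$ is the limsup of $-\frac1n\log$ of the least average error probability among codes of length $n$ with at least $e^{nR}$ words. For an input law $P$ and $0\le\gamma\le\infty$, put
$$E_{sp}(R,P)=\min_{V:\,I(P,V)\le R}D(V\|W|P),\qquad E^\gamma(R,P)=\min_{0\le t\le\gamma}\,[E_{sp}(R+t,P)+t].$$
Omitting $P$ means maximizing over it. Thus $\gamma=0$ gives the sphere-packing exponent $E_{sp}$, and $\gamma=\infty$ gives the random coding exponent $E_r$.

**Previous results.** The classical bounds are $E_r\le E\le E_{sp}$, and the lower bound holds with a liminf [CK, Ch. 10; G]. The critical rate $R_{cr}$ is the least rate above which the two bounds agree. Shannon, Gallager and Berlekamp [SGB] also found the zero-rate exponent and the straight-line bound. To my knowledge, no result has determined $E$ for a general DMC at positive rates where $E_r<E_{sp}$.

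For the binary symmetric and Gaussian channels, Barg and McGregor [BM] proved $E=E_r$ on an interval below $R_{cr}$, for a range of noise levels. Burnashev [B1, B2] removed the restriction on the noise and enlarged the interval; see also [BL]. These proofs use the distance distributions and special functions of the Hamming cube and the sphere.

**Theorem 1.** *Suppose that some output $y_0$ has $W(y_0|x)>0$ for all $x$. For every $\theta>0$ there is $\gamma>0$ such that*
$$E(R)\le E^\gamma(R)\qquad\text{for all }R\ge\theta.\tag{1}$$
*If $W$ has positive capacity, then $R_{cr}>0$ and:*

*(a) there is $R_*<R_{cr}$ such that $E(R)=E_r(R)$ for all $R\ge R_*$;*

*(b) $E(R)<E_{sp}(R)$ at every $R>0$ where $E_r(R)<E_{sp}(R)$.*

The hypothesis says that $E_{sp}(R)$ is finite for all $R>0$. It covers all channels with positive transition probabilities, the erasure channels and the Z-channel. Some hypothesis is needed, since both conclusions fail for a noiseless channel.

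We regard a code as a family of $M\ge2$ output laws $W_x$. Let $P_e$ and $P_{\max}$ be its least average and least maximal error probabilities. Put
$$U=\frac1M\sum_{x\ne x'}\sum_y\min(W_x(y),W_{x'}(y)).$$
The union bound is $P_e\le U/2$.

For a finitely supported law $\mu$ on distributions $w$ over $\mathcal Y$, let $\mu^\sharp$ be the law of $(w,w',Y)$ proportional to $\mu(w)\mu(w')\sqrt{w(y)w'(y)}$. Define
$$\mathcal D(\mu)=\mathbb E_{\mu^\sharp}\log\frac{\mu^\sharp(Y\mid w)}{w(Y)}.$$
Let $E^\sharp$ be the maximum of $\mathcal D$ over laws on the rows of $W$. For comparison, when $\mu$ maximizes Gallager's $E_0(1,\cdot)$, the number $\mathcal D(\mu)$ is the usual critical exponent $E_0(1,\mu)-E_0'(1,\mu)$.

**Theorem 2.** *For every DMC and every $\delta>0$ there is $K$ such that every code, of any length $n$, with $P_{\max}\le e^{-n(E^\sharp+\delta)}$ satisfies $U\le KP_e$.*

### 1.2 Stationary point processes

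In the model of Anantharam and Baccelli [AB], the codebook is a stationary ergodic point process in $\mathbb R^n$ of intensity $e^{nR}$. The decoding regions are disjoint, measurable and translation-covariant. The noise has i.i.d. coordinates with density $f$. Let $p_n$ be the infimum of the Palm error probability over all processes and decoders.

**Theorem 3.** *Suppose that $f>0$, that $\int\sqrt f\,|\log f|<\infty$, and that $\log f(\cdot-a)-\log f$ is bounded for some $a\ne0$. Let $g=\sqrt f/\int\sqrt f$, and let $h(g)$ be its differential entropy. There is $\gamma>0$ such that*
$$\lim_n-\tfrac1n\log p_n=-2\log\int\!\sqrt f\;-R\qquad\text{for }-h(g)-\gamma\le R\le-h(g).$$

Here $-h(g)$ is the critical log-intensity. In particular, the lower bound [AB, (96)] for symmetric exponential noise is exact on an interval beyond its critical point $\alpha=2$.

For standard Gaussian noise, write the intensity as $\rho=(2\pi e\alpha^2)^{-n/2}$. Poltyrev [P] determined the exponent for $1\le\alpha\le\sqrt2$. Let $\mathcal E_n$ be the infimum, over processes of intensity $\rho$, of the Palm energy $\mathbb E^0\sum_{x\ne0}e^{-|x|^2/8}$. Put $\alpha_*=\sqrt{2\pi/e}=1.5203\ldots$

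**Theorem 4.** *(a) For every $\alpha>\sqrt2$, $\log p_n=\log\mathcal E_n+O(n^{2/3})$.*

*(b) For $0<\alpha\le\alpha_*$, $\lim-\frac1n\log\mathcal E_n=\frac12+\log\frac\alpha2$. For $\alpha\ge\alpha_*$, $\limsup-\frac1n\log\mathcal E_n\le\frac{e\alpha^2}{4\pi}-\frac12\log\frac{2e}\pi$.*

*Hence Poltyrev's exponent $\frac12+\log\frac\alpha2$ is exact for $\sqrt2<\alpha\le\alpha_*$.*

This interval has length $\frac12\log(\pi/e)=0.0723\ldots$ nats. Burnashev's interval for the power-constrained channel at high signal-to-noise ratio has length $0.0686\ldots$ [B1].

After rescaling to unit density, (b) says that the least energy for the potential $e^{-a|x|^2}$ is $(\pi/a)^{n/2}e^{o(n)}$ whenever $a\le\pi^2/2$. Cohn and de Courcy-Ireland [CC] proved this, with a sharper error term, for $a<4\pi/e$.

### 1.3 Method and scope

We give the decoder a slightly degraded copy of the output. This leaves a code of very low rate on a very noisy channel. For that code we prove a lower bound on $U$ with no loss in the exponent, and we show that $U$ is tight.

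Several ideas have precedents. The localization descends from the Elias–Bassalygo argument and [SGB]. Positive definite minorants go back to Delsarte and Yudin. The need to find symmetric pairs of codewords appears in Berlekamp's zero-rate bound. Weighting pairs by their contribution to the union bound appears in [B1, Prop. 3], which states an exponent-level tightness result for spherical codes. The Mellin multiplier in §5.2 is adapted from OpenAI's determination of the Cohn–Elkies exponent [O]; we prove everything we need about it.

The constant $\gamma$ is small and is not optimized. We do not determine the reliability function at all rates.

## 2. Tightness of the union bound

Theorem 2 is the case $c\equiv E^\sharp$ of the following statement.

**Proposition 5.** *Let $\mathcal W$ be a set of distributions on a finite set $\mathcal Y$ whose nonzero entries are at least $e^{-b}$, where $b>0$. Let $c:\mathcal W\to[0,\infty)$ be bounded, with $\mathcal D(\mu)\le\mathbb E_{\mu^\sharp}c(w)$ for all $\mu$. For every $\delta>0$ there is $K$ with the following property. If $W_x=\bigotimes_{i\le n}w_{x,i}$ with $w_{x,i}\in\mathcal W$, and*
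$$\log(1/P_{\max})\ge\max_x\sum_i c(w_{x,i})+\delta n,\tag{2}$$
*then $U\le KP_e$.*

*Proof.* Note that $P_e=0$ forces $U=0$. Suppose that a sequence of codes satisfies (2) and has $U/P_e\to\infty$. Fix a large $\Delta\ge4b+2$. Below, $o(1)$ refers to this sequence and is uniform in the coordinate $i$.

**Step 1: a measure on long lists.** For $\tau\in\mathbb R$ put
$$\mathcal L(y,\tau)=\{x:\tau\le\log W_x(y)\le\tau+\Delta\},\qquad Z=\int\sum_y\sum_{x\ne x'\in\mathcal L(y,\tau)}\sqrt{W_x(y)W_{x'}(y)}\,d\tau.$$
For fixed $y$, let $x_0$ be a most likely word and set $e(y)=\sum_{x\ne x_0}W_x(y)$. Then $\sum_ye(y)=MP_e$.

The pairs containing $x_0$ contribute $2e(y)$ to $MU$. Let $N_k$ count the other words with $\log W_x(y)\in[k,k+1)$. Their pairs contribute at most a constant times
$$\sum_{k,l}N_ke^{k/2}\,N_le^{l/2}\,e^{-|k-l|/2}\le C\sum_kN_k^2e^k\le C\sum_kN_k(N_k-1)e^k+Ce(y).$$
Two words in the same unit bin share a list for a set of $\tau$ of measure at least 1. Hence $MU\le C'(Z+MP_e)$, and so $Z/(MP_e)\to\infty$.

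Let $\mathbb P$ be the law of $(X,X',Y,\tau)$ proportional to the integrand of $Z$. Within a list, $\sqrt{W_xW_{x'}}\le e^{\Delta/2}\min(W_x,W_{x'})$. So lists of size at most $N$ contribute at most $2N\Delta e^{\Delta/2}MP_e$ to $Z$. Therefore $|\mathcal L(Y,\tau)|\to\infty$ in probability. Also,
$$\mathbb P(X=x\mid Y,\tau)\le e^\Delta/|\mathcal L(Y,\tau)|.\tag{3}$$
Given $(Y,\tau)$, the pair $(X,X')$ consists of two independent draws conditioned to be distinct. This conditioning changes the law by $o(1)$ in total variation.

**Step 2: the ends of the window.** Let $u=\log W_X(Y)-\tau$ and $u'=\log W_{X'}(Y)-\tau$. Given $(X,X',Y)$, the variable $\tau$ is uniform on an interval of length $\Delta-|u-u'|$. Hence $\mathbb P(u<b,\,u'<b)\le b/(\Delta-b)$.

Approximate conditional independence and Jensen's inequality give $\mathbb P(u<b)^2\le b/(\Delta-b)+o(1)$. The same holds at the upper end. So both $u$ and $u'$ lie in $[b,\Delta-b]$, except with probability $\eta+o(1)$, where $\eta=4\sqrt{b/(\Delta-b)}$.

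**Step 3: one coordinate.** Fix $i$ and let $\mathcal F=(Y_{-i},\tau)$. Put
$$W_x^{-i}=\prod_{j\ne i}w_{x,j}(Y_j),\qquad S=\{x:\tau+b\le\log W_x^{-i}\le\tau+\Delta\}.$$
By Step 2, the event $G=\{X,X'\in S\}$ has probability at least $1-\eta-o(1)$. A word $x\in S$ belongs to the list for every value of $Y_i$ that is possible under $w_{x,i}$. Thus, given $\mathcal F$ and $G$, the law of $(X,X',Y_i)$ is proportional to
$$\mu(x)\mu(x')\sqrt{w_{x,i}(y)w_{x',i}(y)}\;1_{x\ne x'},$$
where $\mu$ is the probability on $S$ proportional to $\sqrt{W_x^{-i}}$.

Define $\mathbb P_i$ by drawing $\mathcal F$ from $\mathbb P(\cdot\mid G)$ and then using these weights without the indicator. The added diagonal has weight $\sum_x\mu(x)^2\le e^\Delta/|S|$. The total weight is at least $1/|\mathcal Y|$, by Cauchy–Schwarz. By (3), $\mathbb P(G,\,|S|\le N)=o(1)$ for every fixed $N$. So $\mathbb P_i$ is within $\eta+o(1)$ of $\mathbb P$ in total variation.

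Consider
$$d_i=-\mathbb E\log w_{X,i}(Y_i)-H(Y_i\mid X,\mathcal F).$$
Under $\mathbb P_i$ this is an average of values of $\mathcal D$, so it is at most $\mathbb E_i\,c(w_{X,i})$.

Both sides of this inequality are uniformly continuous in total variation. The expectations have bounded integrands. For the entropy, write $H(Y_i\mid X,\mathcal F)=\inf_q\mathbb E[-\log q(Y_i\mid X,\mathcal F)]$ and mix $q$ with the uniform law. This shows that a change of $\kappa$ in total variation changes the entropy by at most $\kappa\log(|\mathcal Y|/\kappa)-\log(1-\kappa)$. So, if $\Delta$ was chosen large enough, then eventually
$$d_i\le\mathbb E\,c(w_{X,i})+\delta/2\quad\text{under }\mathbb P,\text{ for all }i.$$

**Step 4: change of measure.** Since $H(Y\mid X,\tau)\ge\sum_iH(Y_i\mid X,Y_{-i},\tau)$,
$$D(\mathbb P_{X,\tau,Y}\,\|\,\mathbb P_{X,\tau}\otimes W_X)\le\sum_id_i\le\max_x\sum_ic(w_{x,i})+\delta n/2.$$
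By (3), every decoder errs with probability $1-o(1)$ under the first law. Some decoder errs with probability at most $P_{\max}$ under the second. By data processing, the divergence is at least $(1-o(1))\log(1/P_{\max})-o(1)$. As $c$ is bounded, this contradicts (2). ∎

## 3. Very noisy channels

Write $B(P,Q)=\sum_y\sqrt{P(y)Q(y)}$. For Bernoulli laws we also write $B(p,q)$ in terms of the parameters.

**Proposition 6.** *For every $\Lambda\ge2$ there is $\varepsilon_0>0$ with the following property. Fix $0<\varepsilon\le\varepsilon_0$ and $q\in[\varepsilon/\Lambda,\Lambda\varepsilon]$. Consider a code consisting of $M=\lceil\exp(\varepsilon^{5/4}n)\rceil$ laws*
$$W_x=\bigotimes_{i\le m}\mathrm{Ber}(p_{x,i}),\qquad m\le n,\quad p_{x,i}\in\{0\}\cup[\varepsilon/\Lambda,\Lambda\varepsilon].$$
*Suppose that $d\ge\varepsilon n/\Lambda$ and that $B(W_x,\mathrm{Ber}(q)^{\otimes m})^2\ge e^{-d}$ for all $x$. Then, as $n\to\infty$, uniformly in $m$, $d$ and the code,*
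$$P_{\max}\ge M\,e^{-d-O(n^{3/4})}.$$

We use a standard saddle-point fact, here and in §5.

**Lemma 7.** *Fix $c,C>0$, and let $I=[-\pi,\pi]$ or $I=\mathbb R$. Let $f:I\to\mathbb C$ be $C^3$, with $f(-\phi)=\overline{f(\phi)}$ and $f(0)=f'(0)=0$. Suppose that $|f''|,|f'''|\le CT$ on $[-1,1]$ and that $|e^{f(\phi)}|\le(1+c\phi^2)^{-cT}$ on $I$. If $T\ge T_0(c,C)$, then $\int_Ie^f>0$.*

*Proof.* Along a sequence of counterexamples with $T\to\infty$, we may assume that $f''(0)/T\to-a$, where $a\ge2c^2$. Substitute $\phi=u/\sqrt T$. Dominated convergence, with majorant $(1+c^2u^2)^{-1}$, gives $\sqrt T\int e^f\to\int e^{-au^2/2}du>0$. ∎

*Proof of Proposition 6.* We may assume that $P_{\max}\le Me^{-d}$. Throughout, $\varepsilon$ is small in terms of $\Lambda$, and $n$ is large in terms of $\varepsilon$. Implied constants in Steps 1 and 2 depend only on $\Lambda$.

**Step 1: the union bound is tight.** Let $\mu$ be a law on admissible parameters $p$. Put $r=\sqrt p$, $\bar r=\mathbb E_\mu r$ and $\omega=\sqrt{\Lambda\varepsilon}$. Under $\mu^\sharp$, the marginal of $p$ is $\mu\cdot(1+O(\varepsilon))$, and $\mu^\sharp(Y=1\mid p)=r\bar r\,(1+O(\varepsilon))$.

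For $v,p=O(\varepsilon)$, the binary divergence is $v\log(v/p)-v+p+O(\varepsilon^2)$. Also $\bar r/r\le\Lambda$ whenever $r\ne0$. Hence
$$\mathcal D(\mu)=\operatorname{Var}_\mu r-\bar r\,\mathbb E_\mu[r\log(r/\bar r)]+O(\varepsilon^2)\le\Big(1-\frac{\bar r}{2\omega}\Big)\operatorname{Var}_\mu r+O(\varepsilon^2),$$
where we used $(r\log r)''\ge1/\omega$ on $(0,\omega]$.

Now $\mathbb E_\mu(r-\sqrt q)^2=\operatorname{Var}_\mu r+(\bar r-\sqrt q)^2\le\omega^2$, and $\sqrt q\ge\omega/\Lambda$. Either $\bar r\ge\omega/(2\Lambda)$ or $(\bar r-\sqrt q)^2\ge\omega^2/(4\Lambda^2)$. In both cases,
$$\mathcal D(\mu)\le\mathbb E_{\mu^\sharp}c(p),\qquad c(p)=\Big(1-\frac1{4\Lambda^2}\Big)(\sqrt p-\sqrt q)^2+C\varepsilon^2.$$
Since $(\sqrt p-\sqrt q)^2\le-2\log B(p,q)$,
$$\sum_ic(p_{x,i})\le d-\frac{\varepsilon n}{4\Lambda^3}+C\varepsilon^2n\le d-\log M-\varepsilon^2n.$$
Proposition 5 with $\delta=\varepsilon^2$ gives $U\le KP_e$, with $K$ independent of $n$. It remains to prove that $U\ge Me^{-d-O(n^{3/4})}$.

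**Step 2: a positive definite approximate minorant.** Put $\xi(p)=\tan(\arcsin\sqrt p-\arcsin\sqrt q)=O(\sqrt\varepsilon)$. The addition formula for the cosine gives
$$B(p,p')=B(p,q)\,B(p',q)\,(1+\xi(p)\xi(p')).\tag{4}$$
For a pair $x,x'$, let $z_i=\xi(p_{x,i})\xi(p_{x',i})$, $s=\sum_iz_i$ and $k(x,x')=\prod_i(1+z_i)$. Then
$$B(W_x,W_{x'})\ge e^{-d}k(x,x').\tag{5}$$

Set $L=\varepsilon^{7/4}n$ and define
$$\Psi(\zeta)=\sum_i\log(1+\zeta z_i)+L(\zeta+\zeta^{-1}-2),\qquad h(x,x')=\frac1{2\pi}\int_{-\pi}^\pi e^{\Psi(\varrho e^{i\phi})}d\phi.$$
The integral does not depend on $\varrho\in(0,2]$. Expanding the product gives $h=\sum_Jc_{|J|}\prod_{i\in J}z_i$, where $c_j$ is the probability that the difference of two independent Poisson$(L)$ variables equals $j$. Thus $h-c_0$ is a positive semidefinite kernel, and $c_0\ge1/n$.

We claim that
$$|h|\le e^{-L/3}\ \text{ if }s\le-L/2,\qquad0<h\le k\ \text{ if }s>-L/2,\qquad h(x,x)\le\sqrt M.\tag{6}$$
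Write $\Psi(\zeta)=(s+L)\zeta+L/\zeta-2L+\mathcal R(\zeta)$. On $|\zeta|\le2$, the remainder $\mathcal R$ and its first three derivatives are $O(\varepsilon^2n)=O(\varepsilon^{1/4}L)$.

If $s\le-2L$, take $\varrho=\sqrt{L/|s+L|}$. Then $(s+L)\zeta+L/\zeta$ is purely imaginary on the circle. If $-2L\le s\le-L/2$, take $\varrho=1$. In either case $\operatorname{Re}\Psi\le-L/2+O(\varepsilon^{1/4}L)$, which proves the first bound.

If $s>-L/2$, then $\Psi(0+)=\infty$ and $\Psi'(2)>0$. So $\Psi$ attains its minimum over $(0,2]$ at a critical point $\varrho$. Put
$$T=(s+L)\varrho+L/\varrho\ge L/2,\qquad f(\phi)=\Psi(\varrho e^{i\phi})-\Psi(\varrho).$$
Then $|f''|,|f'''|\le2T$, and
$$\operatorname{Re}f=-T(1-\cos\phi)+O(\varepsilon^{1/4}L\phi^2)\le-T\phi^2/10.$$
Lemma 7 gives $h>0$. Moreover $h\le e^{\Psi(\varrho)}\le e^{\Psi(1)}=k$.

Finally, on the diagonal $0\le s=O(\varepsilon n)$, and $\mathcal R\le0$ on $(0,2]$. Evaluating $\Psi$ at $\sqrt{L/(s+L)}$ gives
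$$\log h(x,x)\le2\sqrt{L(s+L)}=O(\varepsilon^{11/8}n)\le\tfrac12\log M.$$
This proves (6).

**Step 3: balanced pairs.** Constants may now depend on $\varepsilon$. Under the product law $\sqrt{W_xW_{x'}}/B(W_x,W_{x'})$, the variable $\log(W_x/W_{x'})$ has variance $O(n)$. Its mean is
$$A(x,x')=\sum_ia(p_{x,i},p_{x',i}),\qquad a(p,p')=\frac{\sum_y\sqrt{w(y)w'(y)}\,\log\frac{w(y)}{w'(y)}}{B(p,p')},$$
where $w=\mathrm{Ber}(p)$ and $w'=\mathrm{Ber}(p')$. Since $\min(u,v)=\sqrt{uv}\,e^{-|\log(u/v)|/2}$, Jensen's inequality gives
$$\sum_y\min(W_x,W_{x'})\ge B(W_x,W_{x'})\,e^{-|A|/2-O(\sqrt n)}.\tag{7}$$

Expand $1/B(p,p')$ in a geometric series using (4). This gives $a(p,p')=\langle F(p),G(p')\rangle$ for bounded maps $F,G$ into real $\ell^2$. As $a$ is antisymmetric, it is the imaginary part of the positive semidefinite kernel $\frac12\langle(G+iF)(p),(G+iF)(p')\rangle$.

Summing over coordinates, we obtain a real kernel $S$ such that $S+iA$ is positive semidefinite and $|S|+|A|=O(n)$. By conjugation and convexity, $S+itA$ is positive semidefinite for all $|t|\le1$. Put $\Theta=n^{-1/4}$. The Schur product theorem gives
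$$\sum_{x,x'}h\,e^{\Theta S}\cos(t\Theta A)\ge c_0M^2\ge M^2/n\qquad(|t|\le1).$$

Let $h_+$ be the restriction of $h$ to pairs with $x\ne x'$ and $s>-L/2$. By (6), replacing $h$ by $h_+$ changes the sum by at most
$$e^{O(n^{3/4})}(M^2e^{-L/3}+M^{3/2})\le M^2/(2n).$$
So $h_+e^{\Theta S}$ has total mass at least $M^2/(2n)$. Let $\nu$ be its normalization. Then $\mathbb E_\nu\cos(t\Theta A)\ge0$ for $|t|\le1$. This expectation is at least $1/2$ for $|t|\le cn^{-3/4}$, because $\Theta A=O(n^{3/4})$. Integrating against $1-|t|$ gives
$$\mathbb E_\nu\Big(\frac{\sin(\Theta A/2)}{\Theta A/2}\Big)^2\ge c'n^{-3/4}.$$
The integrand is at most 1 everywhere, and at most $4/n$ where $|A|>n^{3/4}$. Hence $\nu(|A|\le n^{3/4})\ge1/n$. Since $h_+\le k$,
$$\sum_{x\ne x',\ |A|\le n^{3/4}}k(x,x')\ge M^2e^{-O(n^{3/4})}.$$
Together with (5) and (7), this gives $U\ge Me^{-d-O(n^{3/4})}$. ∎

## 4. Proofs of Theorems 1 and 3

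### 4.1 Localization

Let the nonzero entries of $W$ be at least $e^{-b}$. Let $E(R,P)$ be the supremum of $\limsup-\frac1n\log P_{\max}$ over sequences of constant-composition codes with at least $e^{nR-o(n)}$ words and compositions tending to $P$. Expurgation and passage to a subsequence give $E(R)\le\sup_PE(R,P)$. The sphere-packing bound [CK, Ch. 10] says that $E(R,P)\le D(V\|W|P)$ whenever $I(P,V)<R$.

**Lemma 8.** *For every $\theta>0$ there is $\gamma>0$ with the following property. Suppose that $V\ll W$, that $I(P,V)\ge\theta$, and that $Q=PV$ has $Q(y_0)\ge e^{-b}$. If $0<t\le2\gamma$ and $R>I(P,V)-t$, then*
$$E(R,P)\le D(V\|W|P)+t.$$

*Proof.* Let $(X,Y)\sim P\times V$, and let $\pi_y$ be the law of $X$ given $Y=y$. On the compact set of admissible $(P,V)$, the function $\max_yQ(y)\|\pi_y-\pi_{y_0}\|_1$ is continuous and positive. So some $y_1\ne y_0$ satisfies $Q(y_1)\|\pi_{y_1}-\pi_{y_0}\|_1\ge\theta'$, where $\theta'>0$ depends only on $W$ and $\theta$.

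Obtain $\tilde Y$ from $Y$ by changing $y_1$ to $y_0$ with probability $\varepsilon$. Write $\tilde W,\tilde V,\tilde Q$ for the resulting laws. If $\tilde Y\ne y_0$, then $Y=\tilde Y$. If $\tilde Y=y_0$, then $1_{Y=y_1}$ is a Bernoulli variable. Its parameter is
$$p_x=\frac{\varepsilon W(y_1|x)}{W(y_0|x)+\varepsilon W(y_1|x)}\ \text{ under }W(\cdot|x),\qquad q=\frac{\varepsilon Q(y_1)}{Q(y_0)+\varepsilon Q(y_1)}\ \text{ under }Q.$$
Put
$$I_0=I(X;\tilde Y),\quad J=I(X;Y\mid\tilde Y),\quad D_0=D(\tilde V\|\tilde W|P),\quad D_1=D(V\|W|P)-D_0\ge0.$$
Then $I_0+J=I(P,V)$. Pinsker's inequality gives
$$J\ge\varepsilon Q(y_1)\,D\big(\pi_{y_1}\,\|\,(1-q)\pi_{y_0}+q\pi_{y_1}\big)\ge\tfrac12\varepsilon Q(y_1)(1-q)^2\|\pi_{y_1}-\pi_{y_0}\|_1^2.$$
So there is $\Lambda=\Lambda(W,\theta)$ such that, for small $\varepsilon$, we have $J\ge\varepsilon/\Lambda$, and $p_x,q$ lie in the ranges of Proposition 6.

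The continuous function $\varepsilon\mapsto J-\varepsilon^{5/4}$ vanishes at 0 and is at least $\varepsilon/(2\Lambda)$ for small $\varepsilon$. Hence there is $\gamma=\gamma(W,\theta)>0$ such that every $t\in(0,2\gamma]$ equals $J-\varepsilon^{5/4}$ for some admissible $\varepsilon$. Fix this $\varepsilon$, and choose a small $\eta>0$ with $R>I_0+\varepsilon^{5/4}+2\eta$. Let $M=\lceil\exp(\varepsilon^{5/4}n)\rceil$.

Take a code $\mathcal C$ from the sequence, and any decoder. Degrade the output letters independently. Let $W_{x,u}$ and $Q_u$ be the conditional laws of the output word given the degraded word $u$, under $W_x$ and $Q^{\otimes n}$ respectively. These are Bernoulli products on the coordinates where $u_i=y_0$. Call $(x,u)$ *typical* if $\tilde V_x(u)>0$ and
$$\tilde V_x(u)\le e^{n(I_0+\eta)}\tilde Q^{\otimes n}(u),\qquad\tilde V_x(u)\le e^{n(D_0+\eta)}\tilde W_x(u),\qquad B(W_{x,u},Q_u)^2\ge e^{-n(D_1+J+\eta)}.\tag{8}$$

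If $u\sim\tilde V_x$, then $(x,u)$ is typical with probability $1-o(1)$, uniformly in $x$, by Chebyshev's inequality. For the third condition we use $-2\log B(w,w')\le D(v\|w)+D(v\|w')$, with $v$ the law of $Y$ given $(X,\tilde Y)$. By the chain rule, the right side averages to $D_1+J$.

Call a typical pair *good* if the decoder's error probability under $W_{x,u}$ is less than $Me^{-n(D_1+J+2\eta)}$. Proposition 6, with $d=n(D_1+J+\eta)$, shows that for large $n$ each $u$ is good for fewer than $M$ words. Therefore
$$\frac1{|\mathcal C|}\sum_x\tilde V_x\{u:(x,u)\text{ is good}\}\le\frac M{|\mathcal C|}\,e^{n(I_0+\eta)}\to0.\tag{9}$$
So for some $x$, the words $u$ that are typical but not good have $\tilde V_x$-mass at least $1/2$. The second condition in (8) then gives
$$P_{\max}\ge\tfrac12Me^{-n(D_0+D_1+J+3\eta)}\ge\tfrac12e^{-n(D(V\|W|P)+t+3\eta)}.$$
Let $\eta\downarrow0$. ∎

### 4.2 Proof of Theorem 1

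Let $R\ge\theta$ and $0\le t\le\gamma$. Let $V\ll W$ attain $E_{sp}(R+t,P)$. Mixing $V$ with the constant channel $x\mapsto y_0$ does not increase $I(P,V)$. So the derivative of the divergence in this direction is nonnegative:
$$\sum_xP(x)\log\frac{V(y_0|x)}{W(y_0|x)}-D(V\|W|P)\ge0.$$
By Jensen's inequality, $(PV)(y_0)\ge e^{-b}$.

If $I(P,V)<R$, apply the sphere-packing bound. Otherwise apply Lemma 8 with a parameter $t'\downarrow t$. In both cases $E(R,P)\le E_{sp}(R+t,P)+t$. This proves (1).

For the consequences, put $F(R,P)=E_{sp}(R,P)+R$. We need two facts.

* $F$ is jointly continuous for $R>0$. Lower semicontinuity follows from compactness. Upper semicontinuity follows by mixing a minimizer with the constant channel, which makes the constraint strict.
* $F$ is convex in $R$ and is constant on no interval. On such an interval, the two endpoints would have different minimizers $V$. Their average would give a smaller value at the midpoint, since the divergence is strictly convex and $I(P,\cdot)$ is convex.

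For positive capacity, Gallager's function satisfies $E_0(2)>E_0(1)$ [G, Thm. 5.6.3]. Since $E_{sp}(R)\ge E_0(2)-2R$ and $E_r(R)\le E_0(1)$, we have $R_{cr}>0$.

(a) Take $\theta=R_{cr}/2$. If (a) fails, then by (1) there are $R_k\to R_{cr}$ and $P_k\to P$ with
$$E^\gamma(R_k,P_k)>E_r(R_k)\ge E_r(R_k,P_k).$$
The convex function $F(\cdot,P_k)$ therefore attains its minimum over $[R_k,\infty)$ only beyond $R_k+\gamma$. So it decreases on $[R_k,R_k+\gamma]$. In the limit, $F(\cdot,P)$ is nonincreasing on $[R_{cr},R_{cr}+\gamma]$, and
$$F(R_{cr}+\gamma,P)\ge E_r(R_{cr})+R_{cr}=E_{sp}(R_{cr})+R_{cr}\ge F(R_{cr},P).$$
Thus $F(\cdot,P)$ is constant on that interval, a contradiction.

(b) Take $\theta=R$. Suppose that $E(R)=E_{sp}(R)$, and let $P$ maximize $E^\gamma(R,P)$. Then $E^\gamma(R,P)=E_{sp}(R,P)=E_{sp}(R)$. By convexity, $R$ minimizes $F(\cdot,P)$ over $[R,\infty)$. Hence $E_r(R)\ge E_r(R,P)=E_{sp}(R)$. ∎

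### 4.3 Proof of Theorem 3

For a Poisson process with maximum likelihood decoding, the union and Bhattacharyya bounds give $p_n\le e^{nR}(\int\sqrt f)^{2n}$.

For the converse we follow Lemma 8, with test noise $g$ and with Lebesgue measure in place of $Q$ and $\tilde Q$. Degrade each output coordinate by adding $a\beta$, where $\beta\sim\mathrm{Ber}(\varepsilon)$. The noise densities become
$$f_\varepsilon=(1-\varepsilon)f+\varepsilon f(\cdot-a),\qquad g_\varepsilon=(1-\varepsilon)g+\varepsilon g(\cdot-a).$$
Given the point $x$ and the degraded output $u$, the $\beta_i$ are independent Bernoulli variables with parameters $\varepsilon f(u_i-x_i-a)/f_\varepsilon(u_i-x_i)$. For a suitable $\Lambda$, these lie in $[\varepsilon/\Lambda,\Lambda\varepsilon]$. Put
$$q=\varepsilon,\quad I_0=-h(g_\varepsilon),\quad J=h(g_\varepsilon)-h(g),\quad D_0=D(g_\varepsilon\|f_\varepsilon),\quad D_1=D(g\|f)-D_0.$$
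For $Z\sim g$ we have $J=I(\beta;Z+a\beta)\ge\varepsilon D(g(\cdot-a)\|g_\varepsilon)$. So $J$ is continuous in $\varepsilon$, and $J\ge\varepsilon/\Lambda$ after enlarging $\Lambda$.

Both $g_\varepsilon/g$ and $f_\varepsilon/g^2$ are bounded above and below. Hence the logarithms in (8) are sums of integrable i.i.d. variables, and (8) holds with probability $1-o(1)$.

As before, fewer than $M$ points are good for any given $u$. Campbell's formula gives
$$e^{nR}\,\mathbb E^0\,\mathrm{Leb}\{u:(0,u)\text{ is good}\}=\mathbb E\,\#\{x:(x,0)\text{ is good}\}\le M.$$
This replaces (9), and the rest of the proof is unchanged. We obtain
$$\limsup-\tfrac1n\log p_n\le D(g\|f)+t\qquad\text{when }0<t\le2\gamma\text{ and }R>-h(g)-t.$$
Let $t\downarrow-h(g)-R$, and use $D(g\|f)-h(g)=-2\log\int\sqrt f$. ∎

## 5. Gaussian noise

### 5.1 Error probability and energy

For a set of $M$ points in $\mathbb R^n$, let $W_x$ be the $N(x,I)$ density, and put $\mathcal U=M^{-1}\sum_{x\ne x'}e^{-|x-x'|^2/8}$.

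A $\sqrt n$-separated set has at most $(1+2r/\sqrt n)^n$ points in a ball of radius $r$. So for each $C_1$ there is $C_2$ such that, in any such set and for each $x$,
$$\sum_{x':\,|x-x'|^2>C_2n}e^{-|x-x'|^2/16}\le e^{-C_1n}.\tag{10}$$

**Lemma 9.** *Fix $\delta,C_1>0$. For large $n$, every finite set with $P_{\max}\le(2/e)^{n/2}e^{-\delta n}$ is $\sqrt n$-separated and satisfies*
$$\mathcal U\le e^{n^{2/3}}P_{\max}+e^{-C_1n}.$$

*Proof.* Two points at distance less than $\sqrt n$ force $P_{\max}\ge e^{-n/8-o(n)}$. Since $\frac18<\frac12\log\frac e2$, the set is separated. Suppose that the inequality fails along a sequence with $n\to\infty$.

Draw $X\ne X'$ with probability proportional to $e^{-|X-X'|^2/8}$. Put $Y=(X+X')/2+Z$, with $Z$ standard Gaussian. The joint density is $\sqrt{W_x(y)W_{x'}(y)}/(M\mathcal U)$. By (10),
$$\mathbb E\big[|X-X'|^2;\ |X-X'|^2>C_2n\big]=o(1).\tag{11}$$
So $\log(W_X(Y)/W_{X'}(Y))=\langle Z,X-X'\rangle$ is at most $n^{2/3}$ with probability $1-o(1)$. If $\hat x$ is the nearest-point decoder, it follows that
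$$\mathbb P(X=\hat x(Y))\le o(1)+e^{n^{2/3}/2}P_e/\mathcal U=o(1).$$

Given $Y$, the points $X,X'$ are independent draws from $\mu\propto\sqrt{W_x(Y)}$, conditioned to be distinct. With $\mu^*=\max\mu$,
$$\mathbb P(X=\hat x(Y)\mid Y)\ge\mu^*/2,\qquad\mathbb P(X=x\mid Y)\le\mu^*/(1-\mu^*).$$
Hence $\mu^*\to0$ in probability, and every decoder errs with probability $1-o(1)$.

Let $X''$ be a conditionally independent copy of $X'$ given $(X,Y)$. For distinct points $v,v'$,
$$\mathbb P(X'=v,X''=v'\mid Y)=\sum_{x\ne v,v'}\frac{\mu(x)\mu(v)\mu(v')}{(1-\|\mu\|_2^2)(1-\mu(x))}\ge(1-2\mu^*)\,\mathbb P(X=v,X'=v'\mid Y).$$
Put $u=\mathbb E|X-X'|^2/(8n)$. Using (11), we get $\mathbb E|X'-X''|^2\ge8nu-o(n)$.

For $S$ independent of $Z$, the Fisher information of $S+Z$ is $n-\mathbb E|S-\mathbb E[S\mid S+Z]|^2$ (Brown's identity). So the average Fisher information of $Y$ given $X$ is
$$nj=n-\tfrac18\mathbb E|X'-X''|^2\le n(1-u+o(1)).$$
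Stam's inequality [S] and Jensen's inequality give $h(Y\mid X)\ge\frac n2\log(2\pi e/j)$. Therefore
$$\tfrac1nD(\mathbb P_{X,Y}\|\mathbb P_X\otimes W_X)=u+\tfrac12\log(2\pi e)-\tfrac1nh(Y\mid X)\le1-j+\tfrac12\log j+o(1).$$
The right side is at most $\frac12\log\frac e2+o(1)$. By data processing, the left side is at least $\frac12\log\frac e2+\delta-o(1)$. This is a contradiction. ∎

### 5.2 An auxiliary function

We use the convention $\hat H(\xi)=\int H(x)e^{-i\langle x,\xi\rangle}dx$.

**Lemma 10.** *Fix $\eta>0$. For large $n$ there is a continuous, integrable, positive definite function $H$ on $\mathbb R^n$ such that:*

* *$\hat H(0)=\frac12$ and $H(0)\le\pi^{-n}e^{\eta n}$;*
* *$H(x)\le e^{o(n)}(2\pi)^{-n/2}e^{-|x|^2/2}$, uniformly in $x$;*
* *$H(x)\le0$ for $|x|^2\ge n+4n^{2/3}$.*

*Proof.* Put $\lambda=n/2$ and $\ell=\lambda^{2/3}$. For fixed $\kappa\in(0,1)$ and $A>0$, define the entire functions
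$$\psi(\zeta)=-\kappa\int_0^A\frac{e^{-v}\big[\cosh(v(\zeta+\frac12))-\cosh\frac v2-v\zeta\sinh\frac v2\big]}{v^2\cosh(v/2)}\,dv,\qquad m(z)=e^{\lambda\psi(z/\lambda)}.$$
On the real line $\psi$ is concave, and $\psi(0)=\psi'(0)=0$. So $0<m\le1$ on $\mathbb R$, and $m\to1$ locally uniformly on $\mathbb C$ as $n\to\infty$.

We have $\psi(-1)=-\kappa\int_0^Ae^{-v}\tanh(v/2)\,dv/v$. By Frullani's integral and Wallis's product, this tends to $-\log(\pi/2)$ as $\kappa\to1$ and $A\to\infty$. Fix $\kappa,A$ with $\psi(-1)\le-\log(\pi/2)+\eta$.

**The basic estimate.** For $\sigma>0$, let $\gamma_\sigma(y)=|\Gamma(\sigma+iy)|/\Gamma(\sigma)$. The standard formulas
$$\gamma_\sigma(y)^{-2}=\prod_{k\ge0}\Big(1+\frac{y^2}{(\sigma+k)^2}\Big),\qquad-\log\gamma_\sigma(y)=\int_0^\infty\frac{e^{-\sigma u}(1-\cos uy)}{u(1-e^{-u})}\,du$$
show that $\gamma_\sigma$ increases with $\sigma$, and that $\gamma_\sigma(\sigma\phi)\le(1+\phi^2/4)^{-\sigma/2}$. For $-\lambda-\ell\le a\le\ell$, the substitution $v=\lambda u$ gives
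$$\log\frac{|m(a+iy)|}{m(a)}\le\kappa e^{A\ell/\lambda}\int_0^{A/\lambda}e^{-\lambda u}\,\frac{1-\cos uy}{u^2}\,du.$$
Put $\kappa'=(1+\kappa)/2$. For large $n$ we have $\kappa e^{2A\ell/\lambda}\le\kappa'$, and hence
$$|m(a+iy)|\le m(a)\,\gamma_\sigma(y)^{-\kappa'}\qquad(-\lambda-\ell\le a\le\ell,\quad0<\sigma\le\lambda+\ell).\tag{12}$$
Also $\int\gamma_\sigma(y)^{1-\kappa'}dy=O(\sqrt\lambda)$ for these $\sigma$. By (12), all integrands below decay exponentially on vertical lines, which justifies the contour shifts.

**Definition of $H$.** Put
$$r_1(z)=\frac{\lambda+1}{\lambda+1+z},\qquad r_2(z)=1-\frac1{2(1-z)},\qquad t=\frac{|x|^2}2,\qquad s=\frac{|\xi|^2}2.$$
Integrating upwards along a line with $-\lambda<\operatorname{Re}z<0$, define
$$H(x)=\frac{(2\pi)^{-\lambda}}{2\pi i}\int(mr_1r_2)(z)\,\Gamma(\lambda+z)\,t^{-\lambda-z}dz.$$
The Fourier transform of $(2\pi)^{-\lambda}\Gamma(\lambda+z)t^{-\lambda-z}$ is $\Gamma(-z)s^z$. So
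$$\hat H(\xi)=\frac1{2\pi i}\int(mr_1r_2)(z)\,\Gamma(-z)\,s^zdz.$$
Shifting contours shows that both functions are continuous at the origin. It also shows that they are $O(t^{-\lambda-1})$ and $O(s^{-\lambda-1})$ at infinity, hence integrable. The residues at $z=0$ and $z=-\lambda$ give
$$\hat H(0)=\tfrac12,\qquad H(0)\le(\lambda+1)(2\pi)^{-\lambda}m(-\lambda)\le\pi^{-n}e^{\eta n}.$$

**Positivity of $\hat H$.** Let $G(s)$ be the integral defining $\hat H$, with $r_2$ omitted. Then
$$\hat H=G(s)-\tfrac12\int_1^\infty G(vs)\,v^{-2}dv,\qquad G(\infty)=0.$$
So it suffices to prove that $G'<0$. Put $\Phi(w)=\log m(1-w)+\log\Gamma(w)$ and $F(s)=\frac1{2\pi i}\int_{\operatorname{Re}w=2}e^{\Phi(w)}s^{-w}dw$. Then
$$-\frac{G'(s)}{\lambda+1}=\frac1{2\pi i}\int_{\operatorname{Re}w=2}\frac{e^{\Phi(w)}s^{-w}}{\lambda+2-w}\,dw=\int_0^1F(vs)\,v^{\lambda+1}dv.\tag{13}$$

For $0<\sigma\le\lambda+\ell$, (12) gives $|e^{\Phi(\sigma+iy)-\Phi(\sigma)}|\le\gamma_\sigma(y)^{1-\kappa'}$. In particular $\Phi''(\sigma)\ge(1-\kappa')/\sigma$. Apply Lemma 7 with $T=\sigma$ to
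$$f(\phi)=\Phi(\sigma+i\sigma\phi)-\Phi(\sigma)-i\sigma\phi\,\Phi'(\sigma).$$
Its derivative bounds hold because $\Phi^{(k)}(\sigma+i\sigma\phi)=O(\sigma^{1-k})$ for $k=2,3$, $\sigma\ge1$ and $|\phi|\le1$. We obtain a constant $\sigma_0$ such that
$$F(s)>0\qquad\text{for }e^{\Phi'(\sigma_0)}\le s\le s_1:=e^{\Phi'(\lambda+\ell)}.$$

The left endpoint stays bounded as $n\to\infty$. For bounded $s$, shift the line defining $F$ to $\operatorname{Re}w=-1/2$, which produces the residue $m(1)$. Dominated convergence, using (12) with $\sigma=1$, shows that $F(s)\to e^{-s}$ uniformly for bounded $s$. Thus $F>0$ on $(0,s_1]$, and (13) gives $G'<0$ there.

For $s\ge s_1$, shift the line in (13) to $\operatorname{Re}w=\lambda+\ell$:
$$-\frac{G'(s)}{\lambda+1}=e^{\Phi(\lambda+2)}s^{-\lambda-2}+O\big(\sqrt\lambda\,e^{\Phi(\lambda+\ell)}s^{-\lambda-\ell}\big).$$
The function $\Phi(\sigma)-\sigma\log s$ has nonpositive derivative at $\lambda+\ell$, and its second derivative is at least $c/\lambda$. So the relative error is $O(\sqrt\lambda\,e^{-c'\ell^2/\lambda})=o(1)$. Hence $G'<0$ everywhere.

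**Upper bounds on $H$.** Let $\sigma\in[1,\lambda]$ or $\sigma=\lambda+\ell$. By (12), the integral for $(2\pi)^\lambda H$ along $\operatorname{Re}z=\sigma-\lambda$ is $O(\lambda^2\Gamma(\sigma)t^{-\sigma})$.

For $1\le t\le\lambda+2\ell$, take $\sigma=\min(t,\lambda)$. This gives $(2\pi)^\lambda H=O(\lambda^2e^{2\ell}e^{-t})$. For $t\le1$, use $H\le H(0)\le(\lambda+1)(2\pi)^{-\lambda}$.

For $t\ge\lambda+2\ell$, move the line to $\operatorname{Re}z=\ell$, crossing the pole of $r_2$:
$$(2\pi)^\lambda H=-\tfrac12m(1)r_1(1)\,\Gamma(\lambda+1)\,t^{-\lambda-1}+O\big(\lambda^2\Gamma(\lambda+\ell)\,t^{-\lambda-\ell}\big).$$
The relative error is $O\big(\lambda^2((\lambda+\ell)/t)^{\ell-1}\big)=o(1)$. So $H<0$ in this range. ∎

### 5.3 Proof of Theorem 4

(b) The Poisson process gives
$$\mathcal E_n\le\rho(8\pi)^{n/2}=\big(4/(e\alpha^2)\big)^{n/2}.\tag{14}$$

For the lower bound we use the linear programming bound of Cohn and Kumar [CC, Prop. 2.2]. It states that if a continuous, integrable, positive definite function $H$ lies below the potential, then every configuration of density $\rho$ has energy at least $\rho\hat H(0)-H(0)$. By the ergodic theorem, the same bound holds for Palm energies.

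Fix $\sigma\ge2$ with $\sigma>2\alpha/\alpha_*$. The second condition is equivalent to $\rho^{1/n}>1/(\pi\sigma)$. Let $H_\sigma(x)=\sigma^{-n}H(x/\sigma)$, with $\eta$ so small that $H_\sigma(0)=o(\rho)$. By Lemma 10,
$$e^{-|x|^2/8}\ge(2\pi\sigma^2)^{n/2}\,e^{-n(\sigma^2/8-1/2)-o(n)}\,H_\sigma(x)\qquad\text{for all }x.$$
Hence $\limsup-\frac1n\log\mathcal E_n\le\sigma^2/8+\log(\alpha/\sigma)$. Let $\sigma\downarrow\max(2,2\alpha/\alpha_*)$ and compare with (14).

(a) The union bound gives $p_n\le\mathcal E_n$. Conversely, take a process and a decoder whose error probability $p$ is close to $p_n$. Keep only the points whose conditional error probability is at most $2p$. By Markov's inequality, the remaining process has intensity at least $\rho/2$.

Since $\alpha>\sqrt2$, (14) shows that Lemma 9 applies to every finite subset of this process. Applying it in growing balls and using the ergodic theorem, we find that the Palm energy is at most $2e^{n^{2/3}}p+e^{-C_1n}$.

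Shrink the process by a factor in $[2^{-1/n},1]$ to restore the intensity $\rho$. The terms with $|x|^2\le C_2n$ grow by a bounded factor, and the remaining terms are bounded by (10). Letting $p\downarrow p_n$ gives
$$\mathcal E_n\le C\big(e^{n^{2/3}}p_n+e^{-C_1n}\big).$$
By (b), the last term is negligible when $C_1$ is large. ∎
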